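\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newenvironment{pf}[1][Proof]{\par\smallskip\noindent{\bf #1:}\ }{\hfill\dag\par\medskip}
\newcommand{\rest}{\upharpoonright}
\newcommand{\deep}{\trianglelefteq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hull}{\mathfrak{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LS}{\operatorname{LS}}

\title[Amalgamation implies tameness and stability for modules]{Amalgamation Implies Tameness and Stability in Abstract Elementary Classes of Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that every abstract elementary class of modules with amalgamation is tame and stable. The ring and the strong substructure relation are arbitrary. Both conclusions were previously known from a strongly compact cardinal. In place of the ultraproduct we use a twisted direct sum, which satisfies a form of \L o\'s' Theorem in every abstract elementary class of modules. We also show that tameness without amalgamation, and type shortness with it, are each equivalent to a large cardinal axiom. One of the examples answers two questions of Paolini and Shelah.
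\end{abstract}

\maketitle

\section{Introduction}

Two facts underlie the first-order model theory of modules: a type is determined by its finite parts, and there are few types (Baur and Fisher; see \cite{prest}). In an abstract elementary class (AEC), types are defined through embeddings, and neither fact comes for free. The first becomes \emph{tameness}, isolated by Grossberg and VanDieren \cite{gv}, and the second becomes \emph{Galois stability}. Mazari-Armida \cite{maz21} asked whether every AEC of modules with pure embeddings is stable. See \cite{bon25} for an introduction to the area.

There have been two ways to establish these properties. The first uses the algebra of a particular class. Boney \cite{bon20} modified the ultraproduct so that it omits prescribed types, and showed that the torsion models of a complete theory of modules over a PID form a tame and stable class. Stability is now known under various closure conditions \cite{maz23}, for all classes closed under pure submodules \cite{bema}, and for several strengthenings of purity \cite{hmp}. The second way uses large cardinals. An AEC whose L\"owenheim--Skolem number lies below a strongly compact cardinal is tame \cite{bon14}. Paolini and Shelah \cite{ps} proved that a tame AEC of modules with amalgamation is stable, so a strongly compact cardinal gives stability too. They also built an unstable AEC of abelian groups with pure embeddings (see also \cite{hmw-unstable}), so some hypothesis is needed.

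We show that amalgamation alone is enough. By an \emph{AEC of modules} we mean an AEC $K$, in the language of left modules over some ring $R$, whose members are $R$-modules. Nothing beyond the AEC axioms is assumed about $\prec_K$. As usual, $\LS(K)\geq |R|+\aleph_0$.

\begin{theorem}\label{main}
Let $K$ be an AEC of modules and $\kappa=\LS(K)$. There is a cardinal $\chi<\beth_{(2^\kappa)^+}$ such that the following hold.
\begin{enumerate}
\item If $K$ has amalgamation, then $K$ is $\chi$-tame, even for types of length $\chi$.
\item If $K$ has amalgamation, then $K$ is stable in every infinite $\lambda$ with $\lambda^{2^\kappa}=\lambda$.
\item With or without amalgamation, if $\lambda^\chi=\lambda$ is infinite, then no member of $K$ realizes more than $\lambda$ Galois types over a subset of size $\lambda$.
\end{enumerate}
\end{theorem}

Part (3) says that every AEC of modules is \emph{almost stable} in the sense of \cite{ps}, where this is proved for tame classes. Part (1) contrasts with the situation for general AECs, where Baldwin and Shelah \cite{bs} showed that amalgamation does not prevent failures of tameness.

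A strongly compact cardinal gives tameness without amalgamation, and it also gives type shortness. Even for modules, these two further conclusions need large cardinals. Recall that $\nu$ is \emph{$\sigma^+$-strongly compact} iff every proper $\nu$-complete filter extends to a $\sigma^+$-complete ultrafilter.

\begin{theorem}\label{sharp}
For an infinite cardinal $\sigma$, the following are equivalent.
\begin{enumerate}
\item There is a $\sigma^+$-strongly compact cardinal.
\item Every AEC of modules $K$ with pure embeddings and $\LS(K)\leq\sigma$ is tame.
\item Every AEC of modules $K$ with pure embeddings, amalgamation and $\LS(K)\leq\sigma$ is fully $<\nu$-type short for some $\nu$.
\end{enumerate}
For $\sigma=\aleph_0$, it is enough to test (2) on a single class of torsion-free abelian groups.
\end{theorem}

Boney and Unger \cite{bu} obtained large cardinals from the tameness of all AECs. For modules, the closest earlier examples are those of Herden, Mazari-Armida and Walton \cite{hmw-tame}, whose failures of tameness occur at or below the L\"owenheim--Skolem number. Our class of abelian groups has countable L\"owenheim--Skolem number and is not $\nu$-tame for any $\nu$ below the first measurable cardinal. This answers both parts of \cite[Question 1.6]{ps}.

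The proof of Theorem \ref{main} is organized around the following construction.

\begin{defin}\label{sum-def}
Let $A\subseteq B$ be modules and let $\bar\tau=\langle\tau_i:i\in I\rangle$ be homomorphisms from $A$ to $B$. The \emph{twisted sum} $B[\bar\tau]$ is the quotient of $B\oplus\bigoplus_{i\in I}B$ that identifies each $a\in A$ in the $i$th summand with $\tau_i(a)$ in the initial summand. We write $j:B\to B[\bar\tau]$ for the map from the initial summand and $j_i:B\to B[\bar\tau]$ for the map from the $i$th. Thus
$$j_i(a)=j(\tau_i(a))\qquad\text{for all }a\in A,\ i\in I.$$
\end{defin}

An AEC of modules need not be closed under direct sums or pushouts. However, every $B\in K$ has many submodules $A$ of size at most $\chi$ over which \emph{all} twisted sums belong to $K$. We call them deep submodules. A $K$-embedding is itself a module over a triangular matrix ring, so the same holds for embeddings. Now suppose that two types over $M$ differ, but agree over a suitable deep submodule of $M$. We sum $\lambda$ copies of $M$ over that submodule and use the twists to choose one of the two types on each copy. This gives $2^\lambda$ types over one model. A separate argument gives stability, so this cannot happen. Thus we derive tameness from stability, reversing the order of \cite{ps}.

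Section \ref{prop-sec} develops twisted sums. Section \ref{class-sec} proves Theorem \ref{main}, and shows that AECs of modules have Hanf numbers for maximal models and for amalgamation in ZFC. Section \ref{ex-sec} gives the examples that prove Theorem \ref{sharp}.

Several ingredients have precedents. Lemma \ref{recog} is a form of the definability of AECs in infinitary logic, due to Kueker \cite{kueker} and to Shelah and Villaveces \cite{sv}; we include a proof to obtain the bound we need. The use of invariant subgroups in Proposition \ref{reflect} descends from the Baur--Monk theorem and from Shelah's infinitary version of it \cite{sh977} (see also \cite{banerjee}). Paolini and Shelah already combine \cite{sv} with \cite{sh977} to count syntactic types. The examples adapt the locally split extensions of \cite{bs} and the link between homomorphisms into $\Z$ and compact cardinals found by Eda and Abe \cite{ea} (see also \cite{bm}). Coding by divisibility is also used in \cite{hmw-tame}.

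\section{Properties of $B[\bar\tau]$}\label{prop-sec}

Fix an infinite cardinal $\kappa$ and a ring $S$ of size at most $\kappa$. In this section, modules are left $S$-modules, \emph{small} means of size at most $\kappa$, and tuples have length less than $\kappa^+$. Throughout the paper, $\lambda,\mu,\nu$ are infinite cardinals. We use the AEC axioms as in \cite{baldwin}, including the standard fact that the axioms on unions of chains extend to directed unions.

There are three things to do:
\begin{itemize}
\item recognize the members of an AEC by a back-and-forth condition;
\item find a condition on $A\subseteq B$ under which twisted sums pass this test; and
\item show that this condition holds for many $A$ of bounded size.
\end{itemize}

\subsection{Recognizing models}

\begin{defin}
Let $f$ be an isomorphism from a small submodule of $A$ onto a small submodule of $B$. By recursion on $\alpha$, we say that $f$ is an \emph{$\alpha$-map from $A$ to $B$} iff, for all $\beta<\alpha$,
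\begin{itemize}
\item every small submodule of $A$ containing the domain of $f$ is the domain of a $\beta$-map extending $f$; and
\item every small submodule of $B$ containing the range of $f$ is the range of a $\beta$-map extending $f$.
\end{itemize}
Write $A\equiv_\alpha B$ iff the map $0\to 0$ is an $\alpha$-map from $A$ to $B$. Write $A\subseteq_\alpha B$ iff $A$ is a submodule of $B$ and the identity on each small submodule of $A$ is an $\alpha$-map from $A$ to $B$.
\end{defin}

These are the usual back-and-forth relations for $L_{\infty,\kappa^+}$. By induction on $\alpha$, the $\alpha$-maps are closed under restriction, inverse, composition and finite direct sums, and they include the small restrictions of isomorphisms. An $\alpha$-map is a $\beta$-map for all $\beta<\alpha$, and the converse holds when $\alpha$ is a limit. Also, $A\subseteq_\alpha B$ implies $A\equiv_\alpha B$. We use these facts without comment.

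\begin{lemma}\label{recog}
Let $K$ be an AEC of $S$-modules with $\LS(K)\leq\kappa$. There is an ordinal $\delta<(2^\kappa)^+$ such that
\begin{enumerate}
\item if $A\in K$ and $A\equiv_\delta B$, then $B\in K$; and
\item if $A\subseteq_\delta B$ and one of $A,B$ is in $K$, then $A\prec_K B$.
\end{enumerate}
\end{lemma}

We say that such a $\delta$ \emph{recognizes} $K$. Every larger ordinal then does too.

\begin{pf}
Let $X\in K$ be a small submodule of a module $B$. By recursion, call $X$ \emph{$\alpha$-good in $B$} iff, for every $\beta<\alpha$, each small subset of $B$ is contained in some $X'$ that is $\beta$-good in $B$ and satisfies $X\prec_K X'$. If $X\prec_K B$ is small, then $X$ is $\alpha$-good in $B$ for all $\alpha$, by the L\"owenheim--Skolem and coherence axioms.

A $(2\cdot\alpha)$-map from $A$ to $B$ whose domain $X$ is $\alpha$-good in $A$ has range $\alpha$-good in $B$. To see this by induction, let $\beta<\alpha$ and let $Z\subseteq B$ be small. Extend the map to a $(2\cdot\beta+1)$-map whose range contains $Z$. Choose a $\beta$-good $X'\succ_K X$ containing its domain, and extend again to a $(2\cdot\beta)$-map with domain $X'$. The range of this map is as required.

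\smallskip
{\bf Claim:} There is a limit ordinal $\gamma<(2^\kappa)^+$ such that $X_0\prec_K X_1$ whenever $X_0\subseteq X_1$ are both $\gamma$-good in some module $B$.
\smallskip

Consider the finite chains $X_0\subseteq X_1\subseteq\dots\subseteq X_n$, with $n\geq 1$, of small members of $K$ such that $X_0\not\prec_K X_1$ and $X_i\prec_K X_{i+2}$ for all $i\leq n-2$. Their isomorphism types form a tree of size at most $2^\kappa$ under end extension. An infinite branch would give an infinite such chain. Its union is both $\bigcup_i X_{2i}$ and $\bigcup_i X_{2i+1}$, so it is a strong extension of both $X_0$ and $X_1$. This contradicts coherence. Hence the tree has a rank function $\rho$, which decreases along extensions and takes values below some limit $\gamma<(2^\kappa)^+$.

Suppose that $X_0\subseteq X_1$ are $\gamma$-good in $B$ and $X_0\not\prec_K X_1$. We extend the chain inside $B$ so that $X_{n-1}$ and $X_n$ are $(\rho_n+1)$-good, where $\rho_n=\rho(X_0,\dots,X_n)$. Given this for $n$, choose a $\rho_n$-good $X_{n+1}\supseteq X_n$ with $X_{n-1}\prec_K X_{n+1}$. Then $\rho_{n+1}+1\leq\rho_n$, so the construction continues. This produces an infinite descending sequence of ordinals, and the claim follows.

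Let $\delta=\gamma+2$, and note that $2\cdot\gamma=\gamma$. Suppose that $A\in K$, $A\equiv_\delta B$, and $Z\subseteq B$ is small. Choose a $(\gamma+1)$-map whose range contains $Z$, and extend it to a $\gamma$-map whose domain is a strong submodel of $A$. Its range is $\gamma$-good in $B$. By the claim, the $\gamma$-good submodules of $B$ therefore form a $\prec_K$-directed system with union $B$. So $B\in K$, and each of them is strong in $B$. This proves (1).

If $A\subseteq_\delta B$ and one of them is in $K$, then both are, by (1). Every small $X\prec_K A$ is $\gamma$-good in $B$, hence strong in $B$. Since $A$ is the directed union of these $X$, we get $A\prec_K B$.
\end{pf}

For the rest of the section, fix a limit ordinal $\delta<(2^\kappa)^+$.

\subsection{Deep submodules}

Let $A\subseteq B$, let $Q=B/A$, and let $\pi:B\to Q$ be the quotient map. A \emph{section over} a submodule $Y\subseteq Q$ is a homomorphism $s:Y\to B$ with $\pi s=\mathrm{id}_Y$.

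\begin{defin}
A section over a small $Y\subseteq Q$ is an \emph{$\alpha$-section} iff, for every $\beta<\alpha$ and every small submodule $Y'\supseteq Y$ of $Q$, it extends to a $\beta$-section over $Y'$. We say that $A$ is \emph{$\delta$-split} in $B$ iff the section over $0$ is a $\delta$-section. We say that $A$ is \emph{deep} in $B$, written $A\deep B$, iff $A\subseteq_\delta B$ and $A$ is $\delta$-split in $B$.
\end{defin}

A section $s$ over $Y$ gives an isomorphism
$$\phi_s:\pi^{-1}(Y)\to A\oplus Y,\qquad \phi_s(b)=(b-s\pi(b),\,\pi(b)).$$
We identify $A$ with $A\oplus 0$, so that $\phi_s$ is the identity on $A$.

\begin{lemma}\label{split}
If $s$ is an $\alpha$-section, then every restriction of $\phi_s$ to a small submodule is an $\alpha$-map from $B$ to $A\oplus Q$. In particular, if $A$ is $\delta$-split in $B$, then
$$A\subseteq_\delta B\iff A\subseteq_\delta A\oplus Q.$$
\end{lemma}

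\begin{pf}
We use induction on $\alpha$. Suppose we are given $\beta<\alpha$ and a small submodule of $B$ or of $A\oplus Q$ to which the map must be extended. Extend $s$ to a $\beta$-section $s'$ whose domain contains the image of that submodule in $Q$. Then $\phi_{s'}$ extends $\phi_s$, and a restriction of $\phi_{s'}$ is the required $\beta$-map.

For the last statement, take $s$ to be the section over $0$. Then the identity on each small submodule of $A$ is a $\delta$-map from $B$ to $A\oplus Q$, and we can compose with it or with its inverse.
\end{pf}

In the next lemma, it is important that $\tau$ is an arbitrary homomorphism.

\begin{lemma}\label{pushout}
Suppose that $A\deep B$, that $C\equiv_\delta B$, and that $\tau:A\to C$ is a homomorphism. Form the pushout
$$E=(C\oplus B)/\{(\tau(a),-a):a\in A\},$$
and identify $C$ with its image in $E$. Then $C\subseteq_\delta E$.
\end{lemma}

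\begin{pf}
The canonical map $B\to E$ induces an isomorphism from $Q=B/A$ to $E/C$. By induction on $\alpha$, composing with this map takes $\alpha$-sections of $B\to Q$ to $\alpha$-sections of $E\to Q$. So $C$ is $\delta$-split in $E$. By Lemma \ref{split}, it suffices to show that $C\subseteq_\delta C\oplus Q$.

The same lemma gives $A\subseteq_\delta A\oplus Q$. Let $X\subseteq C$ be a small submodule and $\beta<\delta$. Since $C\equiv_\delta B\equiv_\delta A$, there is a $\beta$-map $f$ from $C$ to $A$ with domain $X$. The identity on $f(X)$ is a $\beta$-map from $A$ to $A\oplus Q$, and $f^{-1}\oplus\mathrm{id}_0$ is a $\beta$-map from $A\oplus Q$ to $C\oplus Q$. The composite of these three maps is the identity on $X$. Since $\delta$ is a limit, we are done.
\end{pf}

We can now prove our substitute for \L o\'s' Theorem.

\begin{theorem}\label{los}
Suppose that $\delta$ recognizes the AEC $K$, that $B\in K$, and that $A\deep B$. Let $\bar\tau=\langle\tau_i:i\in I\rangle$ be any homomorphisms from $A$ to $B$.
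\begin{enumerate}
\item $B[\bar\tau]\in K$, and $j:B\to B[\bar\tau]$ is a $K$-embedding.
\item If $\tau_i$ extends to an automorphism of $B$, then $j_i$ is a $K$-embedding.
\end{enumerate}
\end{theorem}

\begin{pf}
For finite $F\subseteq I$, put $B_F=B[\bar\tau\rest F]$. Then $B_\emptyset=B$, and for $i\notin F$ the module $B_{F\cup\{i\}}$ is the pushout of $A\subseteq B$ along $j\tau_i:A\to B_F$. By Lemma \ref{pushout} and induction on $|F|$, we have $B_F\equiv_\delta B$ and $B_F\subseteq_\delta B_{F\cup\{i\}}$. So the $B_F$ form a $\prec_K$-directed system. Its union is $B[\bar\tau]$, which proves (1).

Suppose that the automorphism $g$ extends $\tau_i$. The automorphism $(x,y)\mapsto(gy,g^{-1}x)$ of $B\oplus B$ preserves $\{(ga,-a):a\in A\}$. It induces an automorphism $h$ of $B_{\{i\}}$ with $j_i=hjg$. Since $j(B)\prec_K B_{\{i\}}\prec_K B[\bar\tau]$, this proves (2).
\end{pf}

\subsection{Finding deep submodules}

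Tuples $\bar a$ from $A$ and $\bar b$ from $B$ of the same length are \emph{$\beta$-equivalent} iff $\bar a\mapsto\bar b$ extends to a $\beta$-map from $A$ to $B$. We call the equivalence classes \emph{$\beta$-classes}.

\begin{defin}
Let $\mu\geq 2^\kappa$. A module $B$ has \emph{width at most $\mu$} iff, for every $\beta<\delta$, the tuples in $B^\kappa$ fall into at most $\mu$ many $\beta$-classes.
\end{defin}

By reindexing and padding with zeros, the same bound then holds in every length $\xi<\kappa^+$. Width is invariant under $\equiv_\delta$.

Every module has width at most
$$\theta:=\beth_\delta(\kappa).$$
Indeed, there are at most $2^\kappa$ many $0$-classes of $\kappa$-tuples. The $\alpha$-class of $\bar a$ is determined by its $0$-class together with, for each $\beta<\alpha$, the set of $\beta$-classes of the tuples $\bar a\bar c$ with $\bar c$ of length $\kappa$. By induction, there are at most $\beth_{\alpha+1}(\kappa)$ many $\alpha$-classes.

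A \emph{$\mu$-closed hull} is an elementary submodel $\hull$ of $(H(\Theta),\in)$, for a sufficiently large regular $\Theta$, that is closed under sequences of length $\mu$ and has $S$, $\kappa$ and $\delta$ as elements. Such a hull includes $\mu+1$. If $\lambda^\mu=\lambda$, then any $\lambda$ prescribed objects belong to a $\mu$-closed hull of size $\lambda$.

\begin{prop}\label{reflect}
Suppose that $B$ has width at most $\mu$. Let $\hull$ be a $\kappa$-closed hull with $B\in\hull$ and $\mu+1\subseteq\hull$, and set $A=B\cap\hull$.
\begin{enumerate}
\item $A\subseteq_\delta B$.
\item If $\hull$ is $\mu$-closed, then $A\deep B$.
\end{enumerate}
\end{prop}

\begin{pf}
Every element of $\hull$ of size at most $\mu$ is a subset of $\hull$. In particular $S$, $\delta$ and $\kappa^+$ are subsets of $\hull$, and $A$ is a submodule. For $\xi<\kappa^+$ we have $A^\xi=B^\xi\cap\hull$. For $\beta<\delta$, the partition of $B^\xi$ into $\beta$-classes is in $\hull$ and has size at most $\mu$, so each class is in $\hull$.

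(1) We show by induction on $\alpha\leq\delta$ that the identity on each small submodule $X\subseteq A$ is an $\alpha$-map from $A$ to $B$. Let $\beta<\alpha$. The domain can be enlarged by using the identity again. To enlarge the range to a small $Y\supseteq X$, enumerate $X$ by $\bar x$ and $Y$ by $\bar y$. Both $\bar x$ and the $\beta$-class of $\bar x\bar y$ are in $\hull$. So there is $\bar y'$ from $A$ such that $\bar x\bar y'\mapsto\bar x\bar y$ is a $\beta$-map from $B$ to $B$. By induction, the identity on its domain is a $\beta$-map from $A$ to $B$, and the composite is as required.

(2) For $\beta<\delta$ and $\xi<\kappa^+$, let $\G^\xi_\beta$ be the set of additive subgroups of $B^\xi$ that are unions of $\beta$-classes. Each of these subgroups is in $\hull$, because $\hull$ is $\mu$-closed. The family $\G^\xi_\beta$ is closed under intersections and increases with $\beta$. If $G\in\G^{\xi+\zeta}_\beta$, then the projection of $G$ to the first $\xi$ coordinates is in $\G^\xi_{\beta+1}$. For $\bar x\in B^\xi$, set
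$$G_\beta(\bar x)=\bigcap\{G\in\G^\xi_\beta:(\bar x+G)\cap A^\xi\neq\emptyset\}.$$
Call $\bar c\in A^\xi$ a \emph{$\beta$-shadow} of $\bar x$ iff $\bar x-\bar c\in G_\beta(\bar x)$. An $\alpha$-shadow is a $\beta$-shadow for all $\beta\leq\alpha$.

\smallskip
{\bf Claim 1:} Every $\bar x$ has a $\beta$-shadow.
\smallskip

There are at most $\mu$ many $\beta$-classes, so $G_\beta(\bar x)$ is already the intersection of some groups $G_i$, $i<\mu$, from the displayed family. Choose $\bar c_i\in(\bar x+G_i)\cap A^\xi$. The sequence $\langle(G_i,\bar c_i):i<\mu\rangle$ is in $\hull$. Hence so is the nonempty set $\bigcap_i(\bar c_i+G_i)=\bar x+G_\beta(\bar x)$, which therefore has an element in $\hull$.

\smallskip
{\bf Claim 2:} If $\bar c$ is a $(\beta+1)$-shadow of $\bar x$ and $\bar y\in B^\zeta$, then some $\bar c\bar d$ is a $\beta$-shadow of $\bar x\bar y$.
\smallskip

Let $G=G_\beta(\bar x\bar y)$, let $G'\in\G^\xi_{\beta+1}$ be its projection, and let $\bar c'\bar d'$ be a $\beta$-shadow of $\bar x\bar y$. Then $\bar x-\bar c'\in G'$, so $G_{\beta+1}(\bar x)\subseteq G'$. Thus $\bar x-\bar c\in G'$ and $\bar c-\bar c'\in G'$. Since $G,\bar c,\bar c'\in\hull$, there is $\bar e\in A^\zeta$ with $(\bar c-\bar c',\bar e)\in G$. Take $\bar d=\bar d'+\bar e$.

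\smallskip
{\bf Claim 3:} If $\bar c$ is a $0$-shadow of $\bar x$ and a finite sum $\sum r_ix_i$ lies in $A$, then $\sum r_i(x_i-c_i)=0$.
\smallskip

Let $a=\sum r_ix_i$ and $G=\{\bar z\in B^\xi:\sum r_iz_i=0\}\in\G^\xi_0$. The coset $\bar x+G$ is the solution set of $\sum r_iz_i=a$. So it is in $\hull$ and meets $A^\xi$. Hence $\bar x-\bar c\in G$.

\smallskip
Let $\pi:B\to B/A$ be the quotient map, and let $\bar c$ be an $\alpha$-shadow of $\bar x$ with $\alpha<\delta$. By Claim 3, the rule $\pi(x_i)\mapsto x_i-c_i$ defines a section over the submodule generated by $\pi(\bar x)$. Every larger small submodule is generated by some $\pi(\bar x\bar y)$. So Claim 2 and induction on $\alpha$ show that this is an $\alpha$-section. By Claim 1, every small submodule of $B/A$ has an $\alpha$-section for every $\alpha<\delta$. That is, $A$ is $\delta$-split in $B$.
\end{pf}

\section{Classes of Modules}\label{class-sec}

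Fix an AEC $K$ of $R$-modules and let $\kappa=\LS(K)$. We first recall the notions involved in Theorem \ref{main}.

\begin{defin}
Consider triples $(\bar a,Z,N)$ with $N\in K$, $Z\subseteq N$, and $\bar a$ a tuple of any length from $N$.
\begin{itemize}
\item Two triples $(\bar a_1,Z,N_1)$ and $(\bar a_2,Z,N_2)$ are \emph{atomically equivalent} iff there are $K$-embeddings $f_\ell:N_\ell\to N^*$ fixing $Z$ pointwise with $f_1(\bar a_1)=f_2(\bar a_2)$. The \emph{Galois type} $gtp(\bar a/Z;N)$ is the class of $(\bar a,Z,N)$ under the transitive closure of this relation. For a type over a model $M$, we require $M\prec_K N$.
\item $K$ is \emph{stable in $\lambda$} iff there are at most $\lambda$ Galois types of elements over each $M\in K$ of size $\lambda$.
\item $K$ is \emph{$\mu$-tame} for types of a given length (by default, length one) iff any two distinct such types over a model $M$ have distinct restrictions to some $M_0\prec_K M$ of size at most $\mu$. It is \emph{tame} iff it is $\mu$-tame for some $\mu$.
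\item $K$ is \emph{fully $<\nu$-type short} iff two tuples with the same index set have the same type over a model whenever all their corresponding subtuples of size less than $\nu$ do.
\end{itemize}
\end{defin}

If $K$ has amalgamation, then atomic equivalence is transitive, and any set of types over $M$ can be realized in a single extension of $M$. We also need the usual monster model construction, stopped at a set stage (see \cite[Chapter 8]{baldwin}).

\begin{fact}\label{monster}
Suppose that $K$ has amalgamation and $\nu\geq\kappa$. Every member of $K$ has a strong extension $N$ such that
\begin{enumerate}
\item every isomorphism between strong submodels of $N$ of size at most $\nu$ extends to an automorphism of $N$; and
\item if $M_0\prec_K N$ has size at most $\nu$, then tuples from $N$ of length at most $\nu$ with the same type over $M_0$ are conjugate under an automorphism of $N$ fixing $M_0$ pointwise.
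\end{enumerate}
\end{fact}

This uses neither joint embedding nor the absence of maximal models. Given a set of isomorphisms between strong submodels of a model, $\omega$ rounds of amalgamation, alternating between the maps and their inverses, extend them all to automorphisms of one extension. One repeats this $\nu^+$ times, adding witnesses to equalities of types and carrying along the automorphisms already built.

We will apply Section \ref{prop-sec} to a second class as well. Let $T$ be the ring of lower triangular $2\times 2$ matrices over $R$. A $T$-module is the same thing as an $R$-homomorphism $f:M\to N$, with underlying group $M\oplus N$. Submodules, direct sums and quotients of $T$-modules are computed componentwise.

Let $K^\to$ be the class of $T$-modules $f:M\to N$ that are $K$-embeddings. Declare a submodule $M\to N$ of $M'\to N'$, both in $K^\to$, to be strong iff $M\prec_K M'$ and $N\prec_K N'$. Then $K^\to$ is an AEC with $\LS(K^\to)\leq\kappa$. Only two points need checking. If $f$ is the union of a chain $f_i:M_i\to N_i$, then each $f_i(M_i)$ is strong in $\bigcup_i N_i$, and hence so is their union. So $f\in K^\to$. For the L\"owenheim--Skolem axiom, choose $M_0\prec_K M$ first, then choose $N_0\prec_K N$ containing $f(M_0)$, and use coherence.

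By Lemma \ref{recog}, we can fix a limit ordinal $\delta<(2^\kappa)^+$ that recognizes both $K$ and $K^\to$. Set
$$\theta=\beth_\delta(\kappa)\qquad\text{and}\qquad\chi=2^\theta.$$
Then $\chi^\theta=\chi<\beth_{(2^\kappa)^+}$. This is the cardinal of Theorem \ref{main}.

\subsection{Stability}

To count Galois types without tameness, we place each tuple in a strong submodel that is generated by few elements over a fixed base. Amalgamation is not needed for this.

\begin{theorem}\label{count}
Suppose that $N\in K$ has width at most $\mu$, that $\mu^\kappa=\mu$, and that $\lambda^\mu=\lambda$. If $Z\subseteq N$ has size at most $\lambda$, then the tuples from $N$ of length at most $\mu$ have at most $\lambda$ Galois types over $Z$.
\end{theorem}

\begin{pf}
By Proposition \ref{reflect}, there is $A\deep N$ of size at most $\lambda$ that contains $Z$. Let $\pi:N\to Q=N/A$ be the quotient map. We have $A\equiv_\delta N$, and $N\equiv_\delta A\oplus Q$ by Lemma \ref{split}. So $A$ and $A\oplus Q$ have width at most $\mu$.

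Let $\bar a$ be a tuple from $N$ of length at most $\mu$. Choose a $\kappa$-closed hull $\hull$ of size $\mu$ that includes $\mu+1$ and has $A$, $Q$ and the entries of $\pi(\bar a)$ as elements. Set $A_0=A\cap\hull$ and $Q_0=Q\cap\hull$. By Proposition \ref{reflect}(1),
$$A_0\subseteq_\delta A\qquad\text{and}\qquad A_0\oplus Q_0\subseteq_\delta A\oplus Q.$$

We first show that $A\oplus Q_0\subseteq_\delta A\oplus Q$. Let $X\subseteq A$ and $Y\subseteq Q_0$ be small submodules and $\beta<\delta$. Choose a $\beta$-map $f$ from $A$ to $A_0$ with domain $X$. Since $A_0\subseteq_\delta A$, it is also a $\beta$-map from $A$ to $A$. Now compose the following $\beta$-maps:
\begin{itemize}
\item $f\oplus\mathrm{id}_Y$, from $A\oplus Q_0$ to $A_0\oplus Q_0$;
\item the identity on $f(X)\oplus Y$, from $A_0\oplus Q_0$ to $A\oplus Q$; and
\item $f^{-1}\oplus\mathrm{id}_Y$, from $A\oplus Q$ to $A\oplus Q$.
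\end{itemize}
The result is the identity on $X\oplus Y$, as required.

Next, let $D=\pi^{-1}(Q_0)$. We show that $D\subseteq_\delta N$. Let $X\subseteq D$ be a small submodule and $\beta<\delta$. Choose a $\beta$-section $s$ of $N\to Q$ over $\pi(X)$. Sections over submodules of $Q_0$ take their values in $D$, so $s$ is also a $\beta$-section of $D\to Q_0$. By Lemma \ref{split}, $\phi_s\rest X$ is a $\beta$-map both from $D$ to $A\oplus Q_0$ and from $N$ to $A\oplus Q$. Since $A\oplus Q_0\subseteq_\delta A\oplus Q$, the identity on $X$ is a $\beta$-map from $D$ to $N$.

So $D\prec_K N$, and $D$ contains $A$ and $\bar a$. It follows that $gtp(\bar a/Z;N)$ is determined by the isomorphism type of $(D,\bar a)$ over $A$. Since $|D/A|\leq\mu$, we can extend $\bar a$ to a list of length at most $\mu+\mu$ that generates $D$ over $A$. The isomorphism type is determined by specifying which linear combinations of this list lie in $A$, and their values. There are at most $\lambda^\mu=\lambda$ possibilities.
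\end{pf}

Every module has width at most $\chi$, so taking $\mu=\chi$ proves Theorem \ref{main}(3). Theorem \ref{main}(2) is the case $\mu=2^\kappa$ of the following.

\begin{cor}\label{stable}
Suppose that $K$ has amalgamation, $\mu^\kappa=\mu$, and $\lambda^\mu=\lambda$. Then there are at most $\lambda$ Galois types of length at most $\mu$ over any $M\in K$ of size at most $\lambda$.
\end{cor}

\begin{pf}
Realize all of these types in one $N\succ_K M$, which we may take to satisfy Fact \ref{monster} with $\nu=\kappa$. Every $\kappa$-tuple of $N$ lies in a small strong submodel. Up to isomorphism, there are at most $2^\kappa$ small modules with a distinguished $\kappa$-tuple. So $\mathrm{Aut}(N)$ has at most $2^\kappa$ orbits on $N^\kappa$, and $N$ has width at most $2^\kappa\leq\mu$. Apply Theorem \ref{count}.
\end{pf}

\subsection{Tameness}

Theorem \ref{main}(1) is the case $\mu=\chi$ of the next result.

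\begin{theorem}\label{tame}
If $K$ has amalgamation and $\mu^\theta=\mu$, then $K$ is $\mu$-tame for types of length at most $\mu$.
\end{theorem}

\begin{pf}
Suppose that $p\neq q$ are types over $M$ of the same length, at most $\mu$, that agree over every strong submodel of $M$ of size at most $\mu$. Choose $N\succ_K M$ containing realizations $\bar a$ of $p$ and $\bar b$ of $q$, and satisfying Fact \ref{monster} with $\nu=\mu$. Let $U\in K^\to$ be the inclusion $M\to N$.

Take a $\theta$-closed hull $\hull$ of size $\mu$ that has $R$, $T$, $M$, $N$, $U$ and the entries of $\bar a$ and $\bar b$ as elements. Set $M_*=M\cap\hull$ and $N_*=N\cap\hull$. Then $U_*=U\cap\hull$ is the inclusion $M_*\to N_*$. All modules over $R$ or $T$ have width at most $\theta$, so Proposition \ref{reflect}(2) gives
$$M_*\deep M,\qquad N_*\deep N,\qquad U_*\deep U.$$
In particular $M_*\prec_K M$, so $p$ and $q$ agree over $M_*$. Choose $g\in\mathrm{Aut}(N)$ that fixes $M_*$ pointwise and satisfies $g(\bar b)=\bar a$.

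Fix $\lambda\geq|M|$ with $\lambda^\mu=\lambda$. Let $M^+$ be the twisted sum of $M$ along $\lambda$ copies of the inclusion $M_*\to M$, and let $k_i:M\to M^+$ be the map from the $i$th summand. By Theorem \ref{los}, $M^+\in K$ and each $k_i$ is a $K$-embedding. Also $|M^+|\leq\lambda$. We will find $2^\lambda$ types over $M^+$.

For $X\subseteq\lambda$ and $i<\lambda$, define $\tau^X_i:N_*\to N$ by
$$\tau^X_i=\begin{cases} g\rest N_* & \text{if } i\in X,\\ \text{the inclusion} & \text{if } i\notin X.\end{cases}$$
Let $N_X=N[\bar\tau^X]$, with maps $j^X$ and $j^X_i$. By Theorem \ref{los}, $N_X\in K$ and each $j^X_i:N\to N_X$ is a $K$-embedding.

Each $\tau_i^X$ is the identity on $M_*$. So, paired with the inclusion $M_*\to M$, it is a $T$-homomorphism from $U_*$ to $U$. The twisted sum of $U$ along these homomorphisms is an arrow
$$f_X:M^+\to N_X\qquad\text{with}\qquad f_Xk_i=j^X_i\rest M\quad\text{for all }i<\lambda.$$
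Its domain $M^+$ does not depend on $X$. Now apply Theorem \ref{los}(1) to the class $K^\to$. It says that $f_X\in K^\to$, that is, $f_X$ is a $K$-embedding.

Let $p_X$ be the type over $M^+$ obtained by pulling back $gtp(j^X(\bar a)/f_X(M^+);N_X)$ along $f_X$. Since $\bar a$ and $\bar b$ lie in $N_*$, Definition \ref{sum-def} gives
$$j^X(\bar a)=\begin{cases} j^X_i(\bar b) & \text{if } i\in X,\\ j^X_i(\bar a) & \text{if } i\notin X.\end{cases}$$
Recall that $j_i^X$ is a $K$-embedding of $N$ extending $f_Xk_i$. So if we restrict $p_X$ to $k_i(M)$ and pull it back along $k_i$, we obtain $q$ when $i\in X$ and $p$ when $i\notin X$. As $p\neq q$, the types $p_X$ for $X\subseteq\lambda$ are pairwise distinct. This contradicts Corollary \ref{stable}.
\end{pf}

Thus the theory of tame stable AECs applies to every AEC of modules with a monster model. For instance, the tameness and stability hypotheses in the equivalence of the definitions of superstability \cite{gvas} hold automatically.

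\subsection{Hanf numbers}

Twisted sums recover two more consequences of compactness, with no assumption on $K$. Boney \cite[Section 3]{bon20} obtains the analogue of (1) below for averageable classes.

\begin{prop}\label{hanf}\
\begin{enumerate}
\item Every $M\in K$ with $|M|>\chi$ has proper strong extensions of every size $\lambda\geq|M|$.
\item Suppose that $K$ has amalgamation for models of size $\lambda$. If $M\prec_K N_1,N_2$ with $\chi<|M|$ and $|N_1|,|N_2|\leq\lambda$, then $N_1$ and $N_2$ can be amalgamated over $M$.
\end{enumerate}
\end{prop}

\begin{pf}
Take a $\theta$-closed hull $\hull$ of size $\chi$ that has the given models as elements, and set $M_*=M\cap\hull$. Then $M_*\deep M$ and $M_*\neq M$. Let $M^+$ be the twisted sum of $M$ along $\lambda$ copies of the inclusion of $M_*$. The quotient $M^+/j(M)$ is a direct sum of $\lambda$ copies of $M/M_*$. So $|M^+|=\lambda$, and Theorem \ref{los} gives (1).

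For (2), form the same sum for the inclusions $M\to N_\ell$, viewed as members of $K^\to$. By Theorem \ref{los}, we get $K$-embeddings $M^+\to N_\ell^+$ between models of size $\lambda$, and each is a strong extension of $M\to N_\ell$ in $K^\to$. An amalgam of $N_1^+$ and $N_2^+$ over $M^+$ restricts to an amalgam of $N_1$ and $N_2$ over $M$.
\end{pf}

Grossberg \cite{grossberg} raised the problem of a Hanf number for amalgamation, and Baldwin and Boney \cite{bb} obtained one from a strongly compact cardinal. For modules, one exists in ZFC, although our argument gives no explicit bound.

\begin{cor}
For every infinite $\kappa$ there is a cardinal $\lambda_\kappa$ with the following property. If an AEC of modules with L\"owenheim--Skolem number $\kappa$ has amalgamation in one cardinal $\lambda\geq\lambda_\kappa$, then it has amalgamation over all models of size at least $\beth_{(2^\kappa)^+}$.
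\end{cor}

\begin{pf}
Such a class is determined by its small models and the strong inclusions between them. So, up to renaming the ring, there is only a set of such classes. For each class in which the conclusion fails, choose a triple witnessing this. Let $\lambda_\kappa$ bound the sizes of the chosen models, and apply Proposition \ref{hanf}(2).
\end{pf}

\section{Examples}\label{ex-sec}

We now prove Theorem \ref{sharp}. That (1) implies (2) and (3) is known, and holds for all AECs. Every cardinal above a $\sigma^+$-strongly compact cardinal is again one, so the following applies.

\begin{fact}[{\cite[Theorem 4.5]{bon14}, \cite{bu}}]
If $\nu>\sigma$ is regular and $\sigma^+$-strongly compact, then every AEC with $\LS(K)\leq\sigma$ is $\nu$-tame and fully $<\nu$-type short.
\end{fact}

The theorem in \cite{bon14} is stated for strongly compact $\nu$. Its proof takes an ultraproduct of the witnesses to local equality of types by a fine ultrafilter, and $\LS(K)^+$-completeness of this ultrafilter is all that it uses.

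For the converses, we give two classes for each $\sigma$. In each of them, a locality property of types produces a homomorphism, and the homomorphism produces an ultrafilter.

\subsection{Ultrafilters from homomorphisms}

Fix $\sigma$. We choose a commutative ring $S$ of size $\sigma$, an $S$-module $A$ that is free as an abelian group, and an element $e\in A$.
\begin{itemize}
\item If $\sigma=\aleph_0$, let $S=\Z$ and $A=\Z e$.
\item If $\sigma>\aleph_0$, let $S=\Z[t_\alpha:\alpha\leq\sigma]$, and let $A$ have $\Z$-basis $\{e\}\cup\{d_\alpha:\alpha<\sigma\}$. Put $t_\alpha d_\alpha=t_\sigma d_\alpha=e$ for $\alpha<\sigma$, and let all other products of a variable with a basis element be $0$.
\end{itemize}
For a module $P$ that is torsion-free as a group, write $P[1/n]$ for $P\otimes_\Z\Z[1/n]$ and $p^\omega P$ for $\bigcap_k p^kP$. Set $A'=A[1/6]$. When $\sigma>\aleph_0$, the elements of $A'$ killed by all the $t_\alpha$ are exactly those of $\Z[1/6]e$.

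\begin{lemma}\label{onto}
An injective $S$-homomorphism $f:A'\to A'$ whose image is a pure subgroup is surjective.
\end{lemma}

\begin{pf}
We have $f(e)=ue$ for some nonzero $u\in\Z[1/6]$. By purity, no prime $p\geq 5$ divides $u$, so $u$ is a unit. If $\sigma=\aleph_0$, we are done. Otherwise, $f-u$ vanishes on $\Z[1/6]e$, which contains every $t_\alpha A'$. So the image of $f-u$ is killed by all the $t_\alpha$ and lies in $\Z[1/6]e$. Hence $(f-u)^2=0$, and $f$ is invertible.
\end{pf}

For the rest of the section, let $\nu\geq\sigma$, let $F$ be a proper $\nu^+$-complete filter on a set $I$, and let $P=A^I/F$ be the reduced power. We also write $e$ for the class of the constant function $e$. The group $P$ is torsion-free, and $2^\omega P=3^\omega P=0$ by countable completeness.

\begin{lemma}\label{measure}\
\begin{enumerate}
\item If $P_0\subseteq P$ is a submodule of size at most $\nu$ containing $e$, then there is a homomorphism $h:P_0\to A$ with $h(e)=e$.
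\item If there is a homomorphism $h:P\to A'$ with $h(e)=e$, then $F$ extends to a $\sigma^+$-complete ultrafilter.
\end{enumerate}
\end{lemma}

\begin{pf}
(1) Choose representatives $f_y\in A^I$ for $y\in P_0$, with $f_e$ constant. There are at most $\nu$ equations $f_{y+z}=f_y+f_z$ and $f_{ry}=rf_y$, and each holds on a set in $F$. So they all hold at some $i\in I$. Set $h(y)=f_y(i)$.

(2) For $Y\subseteq I$, let $e_Y\in P$ be the class of the function that is $e$ on $Y$ and $0$ elsewhere. Then $h(e_Y)=m(Y)e$ for some $m(Y)\in\Z[1/6]$; when $\sigma>\aleph_0$, this is because every $t_\alpha$ kills $e_Y$. We have $m(I)=1$. We claim that, for pairwise disjoint sets $\langle Y_\alpha:\alpha<\sigma\rangle$ with union $Y$,
$$m(Y_\alpha)=0\text{ for all but finitely many }\alpha,\qquad\text{and}\qquad m(Y)=\sum_{\alpha<\sigma}m(Y_\alpha).$$

Suppose that $\sigma>\aleph_0$. Let $y\in P$ be the class of the function that is $d_\alpha$ on $Y_\alpha$ and $0$ off $Y$. Then $t_\alpha y=e_{Y_\alpha}$ for $\alpha<\sigma$, and $t_\sigma y=e_Y$. So $m(Y_\alpha)$ is the coefficient of $d_\alpha$ in $h(y)$, and $m(Y)$ is the sum of these coefficients. If $\sigma=\aleph_0$, we use that $\Z[1/6]$ is slender: every homomorphism $\Z^\omega\to\Z[1/6]$ depends on only finitely many coordinates \cite[Chapter 13]{fuchs}. Apply this to the composite of $h$ with the map sending $\langle n_k:k<\omega\rangle$ to the class of the function that is $n_ke$ on $Y_k$ and $0$ off $Y$. This proves the claim.

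Let $J=\{Y\subseteq I:m(Z)=0\text{ for all }Z\subseteq Y\}$. By the claim, $J$ is a proper $\sigma^+$-complete ideal, and there is no infinite family of pairwise disjoint sets outside $J$. So some $Y\notin J$ cannot be split into two sets outside $J$. Then $\{Z\subseteq I:Y\setminus Z\in J\}$ is a $\sigma^+$-complete ultrafilter. It extends $F$, since $J$ contains the complement of every set in $F$.
\end{pf}

\subsection{Tameness without amalgamation}

For an $S$-module $N$ that is torsion-free as a group, set $C(N)=2^\omega N\cap 3^\omega N$. Let $K_0$ be the class of such modules that satisfy one of the following:
\begin{enumerate}
\item[(a)] $2^\omega N=0$; or
\item[(b)] $N=2^\omega N+3^\omega N$ and $C(N)\cong A'$.
\end{enumerate}
Order $K_0$ by the pure submodule relation.

If $M$ is pure in $N$, then $p^\omega M=M\cap p^\omega N$, and $C(M)$ is a pure subgroup of $C(N)$. So if $M\prec_{K_0}N$ and $M$ satisfies (b), then $N$ satisfies (b), and $C(M)=C(N)$ by Lemma \ref{onto}. It follows that $K_0$ is closed under unions of chains. Pure submodules inherit (a). They also inherit (b), provided that they contain $C(N)$ and are closed under a fixed choice of decompositions $y=y_2+y_3$ with $y_p\in p^\omega N$. Thus $K_0$ is an AEC with $\LS(K_0)=\sigma$.

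\begin{prop}\label{nontame}
If $K_0$ is $\nu$-tame, then $\nu^+$ is $\sigma^+$-strongly compact.
\end{prop}

\begin{pf}
We must extend the given filter $F$. For a pure submodule $P_0$ of $P$, set
$$N(P_0)=P_0[1/2]\oplus P_0[1/3]\oplus A'.$$
Then $2^\omega N(P_0)=P_0[1/2]\oplus A'$ and $3^\omega N(P_0)=P_0[1/3]\oplus A'$. So $N(P_0)$ satisfies (b), and it is pure in $N(P)$. Identify $y\in P_0$ with $(y,y,0)$. The diagonal map $\Z\to\Z[1/2]\oplus\Z[1/3]$ has torsion-free cokernel and so is pure. Tensoring with $P_0$ shows that $P_0$ is a pure $S$-submodule of $N(P_0)$. It satisfies (a), so $P_0\prec_{K_0}N(P_0)$.

Let $a=(e,0,0)$ and $b=(e,0,e)$. Suppose that $e\in P_0$ and $|P_0|\leq\nu$. Extend the map from Lemma \ref{measure}(1) to $h:P_0[1/6]\to A'$. Then
$$(u,v,c)\mapsto(u,v,c+h(u-v))$$
is an automorphism of $N(P_0)$ that fixes $P_0$ and sends $a$ to $b$. Every subset of $P$ of size at most $\nu$ lies in such a $P_0$. By $\nu$-tameness,
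$$gtp(a/P;N(P))=gtp(b/P;N(P)).$$

Consider the following property of a triple $(c,P,N)$ with $P\prec_{K_0}N$:
\begin{center}
$(*)$\quad there is a homomorphism $s:P\to 2^\omega N$ with $s(e)=c$ and $y-s(y)\in 3^\omega N$ for all $y\in P$.
\end{center}
We show that $(*)$ depends only on the Galois type. It suffices to check that, for $c\in N\prec_{K_0}N'$, it holds in $N$ iff it holds in $N'$. It clearly passes upward, so let $s$ witness it in $N'$. Then $c\neq 0$, since $e\notin 3^\omega N'$. As $c\in N\cap 2^\omega N'=2^\omega N$, the module $N$ satisfies (b). Given $y\in P$, write $y=y_2+y_3$ with $y_p\in p^\omega N$. Then
$$s(y)-y_2=y_3-(y-s(y))\in C(N')=C(N).$$
So $s$ takes its values in $N$, and by purity it witnesses $(*)$ there.

The map $y\mapsto(y,0,0)$ witnesses $(*)$ for $a$. Hence some $s$ witnesses it for $b$. Then $y\mapsto s(y)-(y,0,0)$ is a homomorphism from $P$ to $C(N(P))=A'$ that sends $e$ to $e$. Apply Lemma \ref{measure}(2).
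\end{pf}

This proves that (2) implies (1) in Theorem \ref{sharp}, along with its last sentence. If $\nu^+$ is $\aleph_1$-strongly compact, then $\nu^+$ carries a nonprincipal countably complete ultrafilter, so there is a measurable cardinal $\leq\nu$. Taking $\sigma=\aleph_0$, we obtain the following.

\begin{cor}
There is an AEC of torsion-free abelian groups, with pure embeddings and countable L\"owenheim--Skolem number, that is not $\nu$-tame unless there is a measurable cardinal $\leq\nu$.
\end{cor}

Paolini and Shelah \cite[Question 1.6]{ps} ask whether, consistently, an AEC of modules can fail to be $\nu$-tame for unboundedly many $\nu$ below the first strongly compact cardinal, or below $\beth_{(2^{\LS(K)})^+}$. The corollary answers the second question positively in ZFC. It answers the first in Magidor's model \cite{magidor}, where the first strongly compact cardinal is the first measurable.

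\subsection{Type shortness with amalgamation}

Let $K_1$ be the class of $S[x]$-modules $N$ such that $\{y\in N:xy=0\}$ is isomorphic to $A'$ as an $S$-module. Order $K_1$ by the pure submodule relation.

\begin{prop}
$K_1$ is an AEC with amalgamation and $\LS(K_1)=\sigma$. If it is fully $<\nu^+$-type short, then $\nu^+$ is $\sigma^+$-strongly compact.
\end{prop}

\begin{pf}
If $M\prec_{K_1}N$, then the kernel of $x$ on $M$ is a pure subgroup of its kernel on $N$. By Lemma \ref{onto}, the two kernels are equal. Conversely, every pure submodule of $N$ that contains the kernel is in $K_1$. The AEC axioms follow.

For amalgamation, let $M\prec_{K_1}N_1,N_2$ and let $E$ be the pushout. Pushouts of pure embeddings are pure, so both $N_\ell$ are pure in $E$. If $y\in N_2$ and $xy\in M$, then $xy=xz$ for some $z\in M$ by purity. Then $y-z$ is in the kernel of $x$, so $y\in M$. Thus $x$ is injective on $E/N_1\cong N_2/M$. Hence $x$ has the same kernel on $E$ as on $N_1$, and $E\in K_1$.

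Now let $N=P[x]\oplus A'$, where $P[x]=S[x]\otimes_S P$ and $x$ acts as $0$ on $A'$. Then $A'\prec_{K_1}N$. Put $a=(e,0)$ and $b=(e,e)$, and let $\bar c=\langle(xy,0):y\in P\rangle$. Suppose that $P_0$ is a pure submodule of $P$ of size at most $\nu$ containing $e$, and let $h$ be as in Lemma \ref{measure}(1). Then $P_0[x]\oplus A'$ is a strong submodel of $N$, and it has the automorphism
$$(f,z)\mapsto(f,z+h(f(0))).$$
This fixes $A'$ and $xP_0$ pointwise and sends $a$ to $b$. So corresponding subtuples of $a\bar c$ and $b\bar c$ of size at most $\nu$ have the same type over $A'$.

By type shortness and amalgamation, there are $N'\succ_{K_1}N$ and a $K_1$-embedding $g:N\to N'$ that fixes $\bar c$ and sends $a$ to $b$. For $y\in P$, the element $g(y,0)-(y,0)$ is killed by $x$, so it lies in $A'$. This defines a homomorphism from $P$ to $A'$ that sends $e$ to $e$. Apply Lemma \ref{measure}(2).
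\end{pf}

This shows that (3) implies (1), and completes the proof of Theorem \ref{sharp}. Note that $K_1$ is tame and stable by Theorem \ref{main}. So, if there is no $\aleph_1$-strongly compact cardinal, there is a tame and stable AEC of $\Z[x]$-modules with amalgamation that is not fully $<\nu$-type short for any $\nu$.

\end{document}
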